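# One favourite corridor: directed polymers and first-passage percolation in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the directed polymer on $\mathbb Z^d$, in every dimension and throughout the low-temperature phase. We prove that the endpoint localizes in a single bounded region with full density, that the path stays in a single corridor of bounded width at most times, and that the fluctuations of $\log Z_n$ diverge. The method also works at zero temperature. For first-passage percolation with atomless weights bounded away from $0$ and $\infty$, we prove in every dimension that the fluctuations diverge and that the limit shape is $C^1$.

## 1. Results

Throughout, $|\cdot|$ is the $\ell^1$ norm.

### 1.1 Directed polymers

Let $d\ge1$ and let $(\omega_z)_{z\in\mathbb Z\times\mathbb Z^d}$ be i.i.d., non-constant, with all exponential moments finite. Fix $\beta>0$ and put $w_z=e^{\beta\omega_z}$. The polymer measure on nearest-neighbour paths from the origin is
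$$\mu_n(\gamma)=Z_n^{-1}(2d)^{-n}\prod_{i=1}^n w_{i,\gamma_i}.$$
Let $\rho_n$ be the law of $\gamma_n$ under $\mu_n$, and let $x_n^*$ be a mode of $\rho_n$. Put $p=\lim n^{-1}\log Z_n$ and $\lambda=\log\mathbb Ew$. The low-temperature phase is $p<\lambda$, equivalently $\beta>\beta_c$ [CY].

**Theorem 1 (favourite region).** If $p<\lambda$, then for every $\varepsilon>0$ there is a deterministic $K$ such that almost surely
$$\limsup_{N\to\infty}\frac1N\sum_{n<N}\rho_n\{x:|x-x_n^*|>K\}\le\varepsilon .$$

**Theorem 2 (favourite corridor).** If $p<\lambda$, there are paths $\gamma^{*}=\gamma^*(n,\omega)$ such that
$$\lim_{K\to\infty}\sup_n\ \mathbb E\,\mu_n\Big[\tfrac1n\#\{t<n:|\gamma_t-\gamma^*_t|>K\}\Big]=0 .$$

**Theorem 3 (divergence of fluctuations).** If $p<\lambda$, then $\sup_a\mathbb P(|\log Z_n-a|\le K)\to0$ for every $K$. In particular $\operatorname{Var}\log Z_n\to\infty$.

If $p=\lambda$, then $\log Z_n-n\lambda$ converges [JL]. So Theorem 3 characterizes the low-temperature phase.

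**Previous results.** Bates and Chatterjee [BC1] proved that $\rho_n$ is concentrated in one bounded region for a *positive* density of times. Bates [B1] extended this to general lattice walks, and Bakhtin and Seo [BS] to continuous space. These papers leave full density open. Theorem 1 shows that the density can be taken arbitrarily close to one. A favourite region was known only for exactly solvable models in $d=1$ [CN, DZ].

For paths, the best general results give positive overlap with one of boundedly many paths, for Gaussian disorder and under a condition on $p'(\beta)$ [B2]; see also [C]. A corridor of bounded width is listed in [B2] as open even for $d=1$. Divergence of fluctuations was known for $d=1$ [P, BC2]. I know of no such result for $d\ge2$.

### 1.2 First-passage percolation

Give the edges of $\mathbb Z^d$, $d\ge2$, i.i.d. weights $t_e$ whose law is **atomless with compact support in $(0,\infty)$**. Let $T$ be the passage time and $g$ the limiting norm, so that $\mathbb ET(0,x)=g(x)+o(|x|)$.

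**Theorem 4.** For every $K$, $\sup_a\mathbb P(|T(0,x)-a|\le K)\to0$ as $|x|\to\infty$. In particular $\operatorname{Var}T(0,x)\to\infty$.

**Theorem 5.** The norm $g$ is continuously differentiable on $\mathbb R^d\setminus\{0\}$. In particular the limit shape is not a polytope.

**Previous results.** Divergence of fluctuations is known for $d=2$ [NP, PP, DHHX, BC2]. For $d\ge3$ it is a long-standing problem [ADH], and the best lower bound I know on the variance is Kesten's constant [K2].

Differentiability was proved at the edge of the percolation cone in [AD], and for continuum models in [BD]. For planar lattice models it was obtained in 2026; see [CGM] and the planar first-passage argument adapted there. To my knowledge, Theorems 4 and 5 are new for every $d\ge3$.

### 1.3 Method and scope

We view the system from a typical point of the path. The competitors that stay far from this point are summarized by one number: their total Gibbs weight or, at zero temperature, their extra cost. Changing one weight changes this number but not the ergodic type of the local picture. This forces the number either to be trivial or to have a law of exponential type. The argument is in the spirit of the Choquet–Deny theorem and of [RA].

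The second alternative is the familiar behaviour on trees. On $\mathbb Z^d$ we exclude it with Lemma 2.1, which uses polynomial volume growth to show that a gain of size $H$ costs only probability $e^{-o(H)}$.

The proofs give no rates. Theorem 1 concerns a set of times of density close to one, not every time. We treat the classical lattice polymer, not the general walks of [BS].

## 2. Two tools

**Lemma 2.1.** Attach i.i.d. variables to the sites, or to the edge midpoints, of $\mathbb Z^D$. Let $\varphi\neq0$ be a linear functional. Let $W(z,z')\ge0$, defined for $\varphi(z)<\varphi(z')$, be a translation-covariant family such that

* $W(z,z'')\ge W(z,z')W(z',z'')$;
* $W(z,z')$ depends on finitely many variables, all in the slab $\varphi(z)<\varphi\le\varphi(z')$.

Let $a\in[0,\infty]$ be the largest number with $\mathbb P(W(0,y)\ge r)\le r^{-a}$ for all $y$ and all $r>1$. If $0<a<\infty$, then for some $\theta\in(0,a)$,
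$$\sum_{|y|\le N,\ \varphi(y)>0}\mathbb EW(0,y)^\theta=o(N).$$

*Proof.* Order the sites by $\varphi$, breaking ties lexicographically. We first show that
$$\mathbb P(\exists y:\ W(0,y)\ge r)\le r^{-a}\qquad(r>0).\tag{2.1}$$
We may assume $r>1$. Let $f$ be this probability with $y$ restricted to $|y|\le N$. The event that $y$ is the first such site depends only on the slab $0<\varphi\le\varphi(y)$. Restarting from the first site $k$ times gives $f^k\le(2kN+1)^Dr^{-ak}$. Let $k\to\infty$ and then $N\to\infty$. (A similar concatenation appears in [JL].)

Fix $0<\varepsilon<1/(3D)$. By the definition of $a$, there are $y$ and $r_0>1$ with
$$1>\pi:=\mathbb P(W(0,y)\ge r_0)\ge r_0^{-a(1+\varepsilon)}.$$
Put $V=(2N+1)^D$ and let $k=O(\log N)$ be the least integer with $\pi^k\le1/(2V)$. The event
$$E_z=\bigcap_{0\le i<k}\{W(z+iy,z+(i+1)y)\ge r_0\}$$
has probability $\pi^k$. It depends on variables in $\{\varphi>\varphi(z)\}$ within distance $O(\log N)$ of $z$. Split $\{|z|\le N,\ \varphi(z)>0\}$ into $O(\log^DN)$ classes, within each of which the $E_z$ depend on disjoint sets of variables.

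Within one class, the events
$$\{W(0,z)\ge r\}\cap E_z\cap\bigcap_{z'>z}E_{z'}^c$$
are disjoint. By independence, each has probability at least $\frac12\pi^k\,\mathbb P(W(0,z)\ge r)$. Each implies $W(0,z+ky)\ge rr_0^k$. By (2.1), the sum of $\mathbb P(W(0,z)\ge r)$ over the class is at most
$$2\pi^{-k}r_0^{-ak}r^{-a}\le2\pi^{-\varepsilon k}r^{-a}\le 2(2V/\pi)^\varepsilon r^{-a}.$$
For large $N$ the sum over all classes is therefore at most $V^{2\varepsilon}\min(V,r^{-a})$, for every $r>0$. With $\theta=(1-\varepsilon)a$,
$$\sum_z\mathbb EW(0,z)^\theta\le V^{2\varepsilon}\int_0^\infty\theta r^{\theta-1}\min(V,r^{-a})\,dr=V^{3\varepsilon}/\varepsilon=o(N).\qquad\square$$

Let $S$ be a bimeasurable bijection of a Polish space. Call $Y$ and $Y'$ *asymptotic* if $\operatorname{dist}(S^kY,S^{k+k_0}Y')\to0$ as $k\to\infty$, for some $k_0\in\mathbb Z$. On product spaces we use the usual product metrics.

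**Lemma 2.2.** Suppose $(SY,\xi)$ has the same law as $(Y,\xi)$. Then the conditional law $\kappa_Y$ of $\xi$ given $Y$ has a version such that $\kappa_Y=\kappa_{Y'}$ whenever $Y$ and $Y'$ are asymptotic.

*Proof.* Since $S$ is invertible, $\kappa_{SY}=\kappa_Y$ almost surely. So $\kappa_Y$ is a function of the ergodic component $\lim_n n^{-1}\sum_{k<n}\delta_{S^kY}$. Asymptotic points have the same limit. $\square$

## 3. Free-energy estimates for polymers

In Sections 3–5 we assume $p<\lambda$.

For a step law $q$ on the unit vectors, let $Z_n^q(x)$ be the point-to-point partition function and $Z_n^q=\sum_xZ^q_n(x)$. Put
$$p(q)=\lim n^{-1}\mathbb E\log Z_n^q=\sup_n n^{-1}\mathbb E\log Z_n^q\le\lambda .$$
We omit $q$ for the simple random walk. The martingale differences of $\log Z_n^q$, revealed row by row, have conditional exponential moments of order $\pm1$ at most $\mathbb Ew\,\mathbb Ew^{-1}$. This gives the standard bound [LW]
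$$\mathbb E\exp\big(\theta(\log Z^q_n-\mathbb E\log Z^q_n)\big)\le e^{C\theta^2n}\qquad(|\theta|\le1).\tag{3.1}$$

Let $a(q)$ be the exponent of Lemma 2.1 for $W_n(x)=Z_n^q(x)e^{-np(q)}$, with $\varphi$ the time coordinate.

**Lemma 3.1.** If $p(q)<\lambda$, then $a(q)=0$.

*Proof.* If $a(q)>1$, then $\mathbb EW_n(x)$ is bounded, so $\lambda\le p(q)$. If $0<a(q)\le1$, Lemma 2.1 gives $\theta<1$ and $n$ with $c:=\sum_x\mathbb EW_n(x)^\theta<1$. As in [CV], subadditivity of $r\mapsto r^\theta$ gives $\mathbb E(Z^q_{jn}e^{-jnp(q)})^\theta\le c^j$. By Jensen's inequality this contradicts the definition of $p(q)$. $\square$

**Lemma 3.2.** If $q$ is uniform on $\{e_1,\dots,e_d\}$, then $p(q)-\log2<p$.

*Proof.* For $I\subset\{1,\dots,n\}$ of size $k=\lfloor\varepsilon n\rfloor$, let $Z^I$ be the contribution to $Z_n$ of paths that step by $-e_1$ at the times in $I$ and by one of $e_1,\dots,e_d$ otherwise. Jensen's inequality, applied to the weights in the rows $I$, gives
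$$\mathbb E\log Z^I\ge\mathbb E\log Z^q_{n-k}-(n-k)\log2-Ck.$$
Different sets $I$ give disjoint sets of paths. By the arithmetic–geometric mean inequality,
$$p\ge\varepsilon\log(1/\varepsilon)+(1-\varepsilon)(p(q)-\log2)-C\varepsilon.$$
Take $\varepsilon$ small. $\square$

For $u\in\mathbb R^d$ let $q_u(e)=e^{u\cdot e-\Lambda(u)}/2d$, where $\Lambda(u)$ is the normalizing constant. Put $P(u)=p(q_u)+\Lambda(u)$. This is the growth rate of $\sum_xZ_n(x)e^{u\cdot x}$, and it is continuous in $u$.

**Lemma 3.3.** Suppose $|v|<1$ and $p+u\cdot v\le P(u)$ for all $u$. Let $0<\alpha\le1$, and let $x_n$ be reachable in $n$ steps with $x_n/n\to v$. Then
$$\lim n^{-1}\log\mathbb EZ_n(x_n)^\alpha>\alpha p .$$

*Proof.* On reachable points, $\psi(n,x)=\log\mathbb EZ_n(x)^\alpha$ is superadditive and $|\psi|\le Cn$. By the usual superadditivity argument, there is a concave function $G$ on the open unit ball such that $\psi(n,x_n)/n\to G(v)$, and $\psi(n,x)\le nG(x/n)$ for $|x|<n$.

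Suppose $G(v)\le\alpha p$, and let $-\alpha u$ be a supergradient of $G$ at $v$. Using $\psi(n,x)\le\psi(n+2,x)+C$ to include boundary points, we get
$$\mathbb E\big(Z_n(x)e^{u\cdot x-n(p+u\cdot v)}\big)^\alpha\le C\quad\text{for all }n,x.$$
By supermultiplicativity we may take $C=1$. Summing over $x$ and using Jensen's inequality gives $P(u)\le p+u\cdot v$, so equality holds. The display then gives $a(q_u)\ge\alpha$, so $p(q_u)=\lambda$ by Lemma 3.1.

Thus $\lambda+\Lambda(u')-u'\cdot v\ge p$ for all $u'$, with equality at $u$. Hence $v=\nabla\Lambda(u)$ is the drift of $q_u$. Also $u\ne0$, because $p<\lambda$.

We now use [JL, Theorem 2.1]: for a finite-range walk $q$, if $p(q)=\lambda$ and $\beta$ exceeds the $L^2$ threshold $\beta_2(q)$, then $Z_n^qe^{-n\lambda}$ has an almost surely positive limit. The threshold $\beta_2(q)$ is a nonincreasing function of the expected number of collisions of two independent walks.

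The collision probability at time $k$ is the average of $|\hat q|^{2k}$ over the torus. It is at least the average of $(\sum_ic_i\cos\theta_i)^{2k}$, where $c_i=q(e_i)+q(-e_i)$. This last average is convex and symmetric in $c$, so it is at least its value for the simple random walk. Therefore $\beta_2(q_u)\le\beta_2(q_0)\le\beta_c<\beta$.

So $M_n=Z_n^{q_u}e^{-n\lambda}$ converges to some $M_\infty>0$. The convergence holds in $L^1$, since $\mathbb E[M_\infty\mid\mathcal F_j]=M_j\,\mathbb EM_\infty$, where $\mathcal F_j$ is generated by the first $j$ rows.

Let $M_n^K$ be the part of $M_n$ coming from endpoints with $u\cdot(x-nv)\le-K\sqrt n$. By the central limit theorem, $\mathbb E[M_n^K\mid\mathcal F_j]\to c_KM_j$ with $c_K>0$. Following [L], note that given $\mathcal F_j$, both $\operatorname{sgn}(M_n^K-\mathbb E[M^K_n\mid\mathcal F_j])$ and $M_n-M_n^K$ are increasing in the weights. Harris's inequality then gives
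$$\mathbb E\big|M_n^K-\mathbb E[M_n^K\mid\mathcal F_j]\big|\le\mathbb E|M_n-M_j|.$$
Hence $M_n^K\to c_KM_\infty$ in $L^1$. Since $Z_ne^{-np}\ge e^{K\sqrt n}M_n^K$ for every $K$, we get $(\log Z_n-np)/\sqrt n\to\infty$ in probability. This contradicts (3.1) and $\mathbb E\log Z_n\le np$. $\square$

## 4. A single corridor

An *initial law* is a finitely supported probability measure $A$ on sites of one parity. Let $\mu_{A,\ell}$ and $Z_\ell[A]$ be the polymer measure and partition function when the reference walk starts with law $A$.

**Proposition 4.1.** Let $\ell=\ell_j\to\infty$, and let $A=A_j$ be initial laws with $|\operatorname{supp}A|=e^{o(\ell)}$. Then:

(a) $\displaystyle\lim_{K\to\infty}\limsup_j\ \ell^{-1}\sum_{t<\ell}\mathbb E\,\mu_{A,\ell}^{\otimes2}(|\gamma_t-\gamma'_t|>K)=0$.

(b) For any constants $a_j$, $|\log Z_\ell[A]-a_j|\to\infty$ in probability.

*Proof.* **Step 1: the local limit.** Sample $w$, then $\gamma$ from $\mu=\mu_{A,\ell}$, and a uniform time $t<\ell$. Translate space-time so that the *root* $(t,\gamma_t)$ is the origin. Let $\mathbb Q_j$ be the law of
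$$X=(w,\mu,\gamma,U),\qquad U=\log Z_\ell[A]-a_j\in[-\infty,\infty].$$
Paths are extended to all times in any fixed way. Roots within a fixed distance of either end have vanishing probability and are ignored. Weights and paths carry the product topology. The measure $\mu$ lies in the compact space of subprobability measures on two-sided paths, with convergence of the masses of cylinder sets.

The *skeleton* of a path consists of its positions at time $0$ and at the times in a given residue class mod $k$. There are at most $e^{o(\ell)}(2k+1)^{d\ell/k}$ skeletons. Let $f\ge0$ be a function of $k$ consecutive rows of weights. Along a fixed skeleton its translates are independent. Bound the expected maximum over skeletons of their sum by $\log\sum\mathbb E\exp(\cdot)$, and sum over residue classes. This gives
$$\limsup_j\mathbb Q_j[f]\le\log\mathbb Ee^f+d\log(2k+1).\tag{4.1}$$

Take $f=\theta(|\log w_z|-M)_+$, and let $M\to\infty$ and then $\theta\to\infty$. This shows that each $\log w_z$ is uniformly integrable under $(\mathbb Q_j)$. So $(\mathbb Q_j)$ is tight.

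Let $\mathbb Q$ be any subsequential limit. It is invariant under the shift $S$ that moves the root one step along $\gamma$. Let $m$ be the total mass of $\mu$. It suffices to prove that $m=1$ and $|U|=\infty$, $\mathbb Q$-almost surely.

**Step 2: velocity and growth rate.** By the ergodic theorems of Birkhoff and Kingman, the limits
$$v=\lim\gamma_k/k,\qquad s=\lim k^{-1}\log Z_k(\gamma_k)$$
exist $\mathbb Q$-almost surely. Apply (4.1) and (3.1) with $f=k^{-1/2}(\log Z_k^q-kp(q))_+$. We get
$$\mathbb Q\big[(\log Z_k^q-kp(q))_+\big]=o(k)\quad\text{for every }q.\tag{4.2}$$
Taking $q=q_u$ shows that almost surely $s+u\cdot v\le P(u)$ for all $u$. In particular $s\le p$.

In finite volume, $\log Z_\ell[A]$ equals the $\mu$-mean log-weight of the skeleton plus the entropy of the skeleton. The weight of a skeleton is at most the product of the partition functions of its blocks. The two incomplete blocks contribute at most $o(\ell)$ in expectation, since they have $e^{o(\ell)}$ possible locations. Also $\mathbb E\log Z_\ell[A]\ge\mathbb E\log Z_\ell$ by Jensen's inequality. Averaging over residue classes and using uniform integrability,
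$$\mathbb Q[\log Z_k(\gamma_k)]\ge kp-d\log(2k+1).$$
So $\mathbb Q[s]\ge p$, and $s=p$ almost surely.

If $|v|=1$, then $\varsigma\cdot v=1$ for some sign vector $\varsigma$. By the ergodic theorem every step of $\gamma$ then lies in $\{\varsigma_ie_i\}$, and so does every step of every $k$-step path to $\gamma_k$. Then (4.2) and Lemma 3.2 give $s<p$. Hence $|v|<1$ almost surely, and $v$ satisfies the hypotheses of Lemma 3.3.

**Step 3: resampling.** Let $B$ be a finite set of sites. Let $w'$ agree with $w$ off $B$ and be freshly sampled on $B$. We include this randomness in $\mathbb Q$ and write $\mathbb E'$ for the average over it alone. Put
$$h(\sigma)=\prod_{z\in B\cap\sigma}\frac{w'_z}{w_z},\qquad J=1+\mu(h-1),\qquad X'=(w',\,h\mu/J,\,\gamma,\,U+\log J).$$
In finite volume, $X'$ is the configuration for the environment $w'$, and $h(\gamma)/J=\mu'(\gamma)/\mu(\gamma)$. Exchanging $w$ and $w'$ at each fixed root position gives
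$$\mathbb Q\big[F(X,X')\,h(\gamma)/J\big]=\mathbb Q\big[F(X',X)\big]\qquad(F\ge0).\tag{4.3}$$
The identity passes to the limit because $X'$ and $h(\gamma)/J>0$ are continuous in $(X,w')$. In particular, $(X,X')$ and $(X',X)$ have equivalent laws.

Now take $B=[1,k]\times[-k,k]^d$ and put $\zeta_k=Z'_k(\gamma_k)/Z_k(\gamma_k)$. Step 2 and Lemma 3.3 give:
$$\text{for each }\alpha\in(0,1],\ \ \mathbb E'\zeta_k^\alpha\text{ grows exponentially in }k,\ \ \mathbb Q\text{-a.s.}\tag{4.4}$$
On the other hand,
$$\mathbb Q[\min(\zeta_k,1/m)]\le Ck^{2d+1}.\tag{4.5}$$

To prove (4.5), work in finite volume. Let $\mu(z)$ be the probability of visiting $z$, and $\mu(z,y)$ that of visiting both $z$ and $z+(k,y)$. Resampling $z+B$ multiplies the total weight of the latter paths by the corresponding ratio $\zeta$. It does not affect paths that miss $z+B$. Hence
$$\mu'(\text{visit }z+B)\ge\frac{\mu(z,y)\,\zeta}{1+\mu(z)\,\zeta}.$$
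Take expectations and sum over $z$ and $y$. Since $\mu'$ has the law of $\mu$, the left side sums to at most $(2k+1)^d|B|\ell$. Divide by $\ell$, apply Fatou's lemma, and bound the mass of the root by $m$. This proves (4.5).

By Fatou's lemma, (4.4) with $\alpha=1$ and (4.5) show that $m>0$ almost surely. Put
$$\hat\mu=\mu/m,\qquad Y=(w,\hat\mu,\gamma),\qquad r=\hat\mu(h).$$
Then $\hat\mu'=h\hat\mu/r$, so $Y'$ is a function of $(Y,w')$. Also $J=1-m+mr$.

**Step 4: $Y$ and $Y'$ are asymptotic.** It suffices to show that the forward tail $\sigma$-field of $\hat\mu$ is trivial. Reverse martingale convergence then shows that the restrictions of $\hat\mu$ and $\hat\mu'$ to times $\ge k$ merge in total variation.

Two identities between cylinder masses pass to the limit. The first is the Markov property of $\hat\mu$. To state the second, write $\hat\mu(x,y)=\hat\mu(\sigma_0=x,\sigma_n=y)$ and let $Z(x,y)$ be the corresponding partition function. Then
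$$\hat\mu(x,y)\hat\mu(x',y')Z(x,y')Z(x',y)=\hat\mu(x,y')\hat\mu(x',y)Z(x,y)Z(x',y').$$

Fix $\varepsilon>0$ and choose $K$ with $\hat\mu(|\sigma_0|\le K)>1-\varepsilon/2$. By Poincaré recurrence and $|v|<1$, there is $n$ with $\hat\mu(|\sigma_n-\gamma_n|\le K)>1-\varepsilon/2$ and $|\gamma_n|+2K\le n$. All sites of the correct parity in these two balls are joined by $n$-step paths. By the identity above, there is $\eta>0$ such that:

> Some set $\mathcal P$ of pairs has $\hat\mu((\sigma_0,\sigma_n)\in\mathcal P)>1-\varepsilon$, and $\hat\mu(x,y')\ge\eta$ whenever $(x,y),(x',y')\in\mathcal P$.

By recurrence again, the same statement holds at times $(k,k+n)$ for infinitely many $k>0$, with the same $n$ and $\eta$.

Suppose a tail event $E$ has $\varepsilon<\hat\mu(E)<1-\varepsilon$. By the Markov property and Lévy's zero–one law, there are sets $E_k\subset\mathbb Z^d$ with $\hat\mu(E\,\triangle\,\{\sigma_k\in E_k\})\to0$. At large recurrence times $k$, the set $\mathcal P$ contains a pair with $x\in E_k$ and a pair with $y'\notin E_{k+n}$. So $\hat\mu(\sigma_k\in E_k,\ \sigma_{k+n}\notin E_{k+n})\ge\eta$ infinitely often, a contradiction.

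**Step 5: $m=1$.** Suppose $\mathbb Q(m<1)>0$. This event is preserved by $S$ and by resampling, so we may condition on it. Put $\xi=m/(1-m)$. Then $\xi'=r\xi$ and $J=(1+\xi')/(1+\xi)$. So (4.3) becomes
$$\mathbb Q[F(X,X')\,h(\gamma)(1+\xi)]=\mathbb Q[F(X',X)(1+\xi)].$$

Let $\kappa_Y$ be the conditional law of $\xi$ given $Y$, and put $\nu_Y(d\xi)=(1+\xi)\kappa_Y(d\xi)$. Disintegrating the identity over $(Y,Y')$ shows that the image of $\nu_Y$ under $\xi\mapsto r\xi$ is a constant multiple of $\nu_{Y'}$. By Step 4 and Lemma 2.2, $\nu_{Y'}=\nu_Y$.

Take $B$ to be one site charged by $\hat\mu$. Then $r\ne1$ with positive probability. Replacing $r$ by $1/r$ if necessary, for almost every $Y$ there are $r>1$ and $\alpha\in\mathbb R$ with
$$\nu_Y([r^i,r^{i+1}))=r^{(1-\alpha)i}\,\nu_Y([1,r))\qquad(i\in\mathbb Z).$$
Since $\kappa_Y$ is a probability measure, $0<\alpha<1$. So there are constants $c>0$ and $\alpha\in(0,1)$, and a set $\mathcal A$ of values of $Y$ of positive measure, on which
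$$\kappa_Y(m\le\varepsilon)\ge c\,\varepsilon^{1-\alpha}\qquad(0<\varepsilon\le1).$$

The ratio $\zeta_k$ is a function of $(Y,w')$. On $\mathcal A\cap\{\zeta_k\ge1\}$, the conditional mean of $\min(\zeta_k,1/m)$ given $(Y,w')$ is therefore at least $c\,\zeta_k^\alpha$. By (4.5), $\mathbb Q[1_{\mathcal A}\,\mathbb E'\zeta_k^\alpha]\le Ck^{2d+1}$. This contradicts (4.4).

**Step 6: $|U|=\infty$.** Suppose not, and condition on $\{U\in\mathbb R\}$. Now $J=r$, so the density in (4.3) depends only on $(Y,Y')$. As in Step 5, the conditional law of $U$ given $Y$ equals its translate by $\log r\ne0$. No probability measure on $\mathbb R$ has this property. $\square$

**Proof of Theorems 2 and 3.** Take $A=\delta_0$. Part (b) is Theorem 3. By part (a), there is a nonnegative increasing unbounded function $\phi$ with
$$\sup_n\mathbb E\mu_n^{\otimes2}\Big[n^{-1}\sum_{t<n}\phi(|\gamma_t-\gamma_t'|)\Big]<\infty.$$
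Let $\gamma^*$ minimize $\mu_n[\sum_t\phi(|\gamma_t-\gamma^*_t|)]$ and apply Markov's inequality. $\square$

## 5. The endpoint

Put $\Delta_L=Lp-\mathbb E\log Z_L=o(L)$, and define
$$e_L(A)=\mathbb E\log Z_L[A]-Lp,\qquad \delta_\ell(A)=\mathbb E\mu_{A,\ell}^{\otimes2}(|\gamma_\ell-\gamma'_\ell|>3\ell).$$
Jensen's inequality and (3.1) give, uniformly in $A$,
$$e_L(A)\ge-\Delta_L,\qquad e_{L+L'}(A)\ge e_L(A)-\Delta_{L'},\qquad\mathbb E(\log Z_L[A]-Lp)_-=o(L).\tag{5.1}$$

**Lemma 5.1.** Let $\ell=\ell_j\to\infty$. Let $A=A_j$ be initial laws with $\limsup_j e_{C\ell}(A)/\ell\le0$ for every integer $C\ge1$. Then $\delta_\ell(A)\to0$.

*Proof.* By (5.1), the following cannot happen along any subsequence:
$$\mathbb P\big(Z_L[A]\ge e^{Lp+\ell}\big)\to1\quad\text{for some }L=O(\ell).\tag{5.2}$$
Put $c_0=\lambda-p+1$ and $e^{\lambda_2}=\mathbb Ew^2/(\mathbb Ew)^2$. Choose an integer $C$ with $C(\lambda-p)\ge c_0+2$, and then $D>c_0+C\lambda_2$. Write $A=A^++A^-$, where $A^-$ consists of the atoms smaller than $e^{-D\ell}$.

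*The small atoms are negligible.* Let $b$ be the mass of $A^-$. Partition functions of length $C\ell$ started more than $2C\ell$ apart are independent. So the variance of $Z_{C\ell}[A^-]$, divided by its squared mean, is at most
$$b^{-1}e^{-D\ell}(4C\ell+1)^de^{C\lambda_2\ell}.$$
If $b\ge e^{-c_0\ell}$ along a subsequence, this tends to zero and (5.2) follows. So eventually $b<e^{-c_0\ell}$, and $\mathbb EZ_\ell[A^-]\le e^{(p-1)\ell}$. By (5.1), $Z_\ell[A^-]/Z_\ell[A]\to0$ in probability.

*There are few large atoms.* Suppose $|\operatorname{supp}A^+|\ge e^{\eta\ell}$ along a subsequence, with $\eta>0$. By Lemma 3.1 there are $n$, $y$ and $H>0$ with
$$\mathbb P(Z_n(y)\ge e^{np+H})\ge e^{-\eta H/(2D+2)}.$$
Concatenating $\lceil(D+1)\ell/H\rceil$ such blocks gives $L=O(\ell)$ with
$$\mathbb P(Z_L\ge e^{Lp+(D+1)\ell})\ge ce^{-\eta\ell/2}.$$
At least $e^{\eta\ell}(2L+1)^{-d}$ points of $\operatorname{supp}A^+$ have independent partition functions. With probability tending to one, this event occurs at one of them, which gives (5.2).

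So $|\operatorname{supp}A^+|=e^{o(\ell)}$, and Proposition 4.1(a) applies to the normalization of $A^+$. Hence there are times $t<\ell$ with $\mathbb E\mu_{A,\ell}^{\otimes2}(|\gamma_t-\gamma_t'|>\ell)\to0$. In the remaining steps the distance grows by at most $2\ell$. $\square$

**Proof of Theorem 1.** Fix $\varepsilon>0$. By Lemma 5.1 there is $M$ such that $\delta_\ell(A)\le\varepsilon$ whenever $\ell\ge M$ and $\max_{C\le M}e_{C\ell}(A)\le\ell/M$.

We have $e_L(\rho_n)+Lp=\mathbb E[\log(Z_{n+L}/Z_n)\mid\mathcal F_n]$, and for fixed $L$ these logarithms have bounded second moments. Apply the martingale strong law in each residue class mod $L$. Since $n^{-1}\log Z_n\to p$,
$$N^{-1}\sum_{n<N}e_L(\rho_n)\to0\quad\text{a.s.}$$
As $e_L\ge-\Delta_L$, the set $\{n:e_L(\rho_n)>\ell/M\}$ has upper density at most $M\Delta_L/\ell$.

Choose $\ell\ge M$ with $\sum_{C\le M}M\Delta_{C\ell}/\ell\le\varepsilon$. Then the upper Cesàro limit of $\delta_\ell(\rho_n)$ is at most $2\varepsilon$. Since $\delta_\ell(\rho_n)=\mathbb E[\rho_{n+\ell}^{\otimes2}(|x-y|>3\ell)\mid\mathcal F_n]$, the strong law gives
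$$\limsup_N N^{-1}\sum_{n<N}\rho_n^{\otimes2}(|x-y|>3\ell)\le2\varepsilon\quad\text{a.s.}\tag{5.3}$$

So $\rho_n(x_n^*)\ge c:=\frac12(6\ell+1)^{-d}$ outside a set of upper density $4\varepsilon$. At these times,
$$\rho_n(|x-x_n^*|>K)\le c^{-1}\rho_n^{\otimes2}(|x-y|>K).$$
Apply (5.3) again with $c\varepsilon$ in place of $\varepsilon$. $\square$

## 6. First-passage percolation: fluctuations

Rescale so that the weights lie in $[1,b]$ and have essential infimum $1$. Geodesics are almost surely unique, and every geodesic satisfies $|\gamma_i-\gamma_k|\ge|i-k|/b$. Since there is no atom at $1$, counting paths gives $g(x)>|x|$ for $x\ne0$.

Let $B_k=[-k,k]^d$, and let $T_{B_k}$ be the passage time using paths in $B_k$.

**Lemma 6.1.** For each $\alpha>0$ there is $\delta>0$ such that, uniformly in $x,y\in B_k$,
$$\mathbb Ee^{-\alpha T_{B_k}(x,y)}\ge\exp\big(-\alpha[g(y-x)-\delta|y-x|+o(k)]\big).$$

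*Proof.* By Harris's inequality, $\psi(x)=-\alpha^{-1}\log\mathbb Ee^{-\alpha T(0,x)}$ is subadditive. So there is a norm $g_\alpha\le g$ with $g_\alpha(x)\le\psi(x)\le g_\alpha(x)+o(|x|)$.

Move $x$ and $y$ to distance at least $k^{3/4}$ from the boundary of $B_k$, at cost $o(k)$. Cut the segment between them into pieces of length about $\sqrt k$. The geodesics of these pieces stay in $B_k$. Harris's inequality then gives the lower bound $\exp(-\alpha[g_\alpha(y-x)+o(k)])$. It remains to show that $g_\alpha(v)<g(v)$ for all $v\ne0$.

Suppose equality holds at $v$. Choose a linear $\varphi\le g_\alpha$ with $\varphi(v)=g(v)$, and put $X(y)=\varphi(y)-T(0,y)$. Then $\mathbb Ee^{\alpha X(y)}\le1$.

A *bridge* from $z$ to $z'$ is a path whose vertices after the first satisfy $\varphi(z)<\varphi\le\varphi(z')$. Let $W(z,z')$ be the maximum of $e^{\varphi(z'-z)-t(\sigma)}$ over bridges $\sigma$, or $0$ if there are none. In particular $W(z,z)=1$.

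This family satisfies the hypotheses of Lemma 2.1, with $a\ge\alpha$. Also $a<\infty$: since $\varphi(v)>|v|$, some unit vector $e$ has $\varphi(e)>1$, so $\mathbb P(W(0,e)>1)>0$. Let $\theta$ be given by Lemma 2.1.

On the geodesic from $0$ to $y$, let $z$ be the last minimizer of $\varphi$, and let $z'$ maximize $\varphi$ from $z$ onwards. The piece between them is a bridge, so
$$e^{X(y)}\le\max_{z,z'}e^{-|z|-|y-z'|}W(z,z').$$
Hence $\sum_{|y|\le N}\mathbb Ee^{\theta X(y)}=o(N)$. So for some $n\ge1$ we have $c:=\sum_{|y|=n}\mathbb Ee^{\theta X(y)}<1$.

Cut the geodesic from $0$ to $y$ each time it reaches distance $n$ from the previous cut. The pieces are edge-disjoint. We use the van den Berg–Kesten inequality in the form of [K1, Section 4]: the least total time of edge-disjoint paths joining consecutive points $x_0,\dots,x_k$ stochastically dominates a sum of independent copies of the $T(x_{i-1},x_i)$. Summing over the cut points,
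$$\mathbb Ee^{\theta X(y)}\le C\sum_{k\ge|y|/n-1}c^k .$$
By Jensen's inequality $\varphi(v)<g(v)$, a contradiction. $\square$

### The local limit

Let $n=|x_j|\to\infty$, and let $\gamma$ be the geodesic from $0$ to $x=x_j$. Root it at one of its vertices, which we index as $\gamma_0$ and translate to the origin.

For $i<k$, a *detour* from $i$ to $k$ is a path from $\gamma_i$ to $\gamma_k$ that shares no edge and no other vertex with $\gamma$. Its *cost* is its time minus $t(\gamma[i,k])$. For integer intervals $I,J$, possibly unbounded, let $c(I,J)\in[0,\infty]$ be the least cost of a detour from $I$ to $J$.

For arbitrary constants $a_j$, record
$$X=(t,\gamma,c,U),\qquad U=T(0,x_j)-a_j\in[-\infty,\infty],$$
in a compact product space. Define $\mathbb Q_j[F]=n^{-1}\mathbb E\sum_{\text{roots}}F(X)$. These measures have total mass between $1$ and $b+1$.

Let $\mathbb Q$ be any subsequential limit. It is invariant under the shift $S$ along $\gamma$. Put $Y=(t,\gamma)$. Each $c(i,k)$ is a function of $Y$, because $c(i,k)\wedge K$ is a continuous local function for every $K$. Let
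$$v=\lim\gamma_k/k,\qquad s=\lim t(\gamma[0,k])/k.$$
The backward averages have the same limits, and $|v|\ge1/b$. We claim that $\mathbb Q$-almost surely
$$t_e>1\text{ on }\gamma,\qquad s\ge g(v).\tag{6.1}$$

This is a Peierls estimate. Let $F$ be an event depending on the edges within distance $bk$ of the root. Tile $\mathbb Z^d$ by cubes of side $k$, and call a cube bad if $F$ occurs at one of its sites. The bad cubes form a finitely dependent field, with range independent of $k$. The geodesic meets a connected set of $O(n/k)$ cubes and spends $O(k)$ steps in each. Counting lattice animals shows that $\limsup_j\mathbb Q_j(F)$ is small when a cube is bad with small probability, uniformly in $k$.

Apply this with $k=1$ to the event that an edge at the root has weight less than $1+\varepsilon$. Then apply it with large $k$ to $\{\exists\,|y|\le k:T(0,y)<g(y)-\varepsilon k\}$. Here cubes are rarely bad, by the shape theorem and the Lipschitz property of $T$. Both events are open, so (6.1) follows.

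**Proposition 6.2.** Put $\xi=\lim_{R\to\infty}c((-\infty,-R],[R,\infty))$. Then $\xi=\infty$ and $|U|=\infty$, $\mathbb Q$-almost surely.

Theorem 4 follows, because $\mathbb P(|T(0,x_j)-a_j|\le K)\le\mathbb Q_j(|U|\le K)$.

*Proof.* **Step 1: changing one edge.** Replace the weight of $e=\{\gamma_0,\gamma_1\}$ by a fresh weight $t_e'$, and put $\tau=t_e-t'_e$. In finite volume, $\gamma$ remains the geodesic exactly when $D+\tau>0$, where $D=c((-\infty,0],[1,\infty))$.

On this event the new configuration $X'$ has $U'=U-\tau$. Costs of detours with $i\le0<k$ increase by $\tau$, and the other costs do not change. The event that the geodesic is the same in both environments is symmetric. Hence
$$\text{restricted to }\{D+\tau>0\},\text{ the law of }(X,X')\text{ is symmetric.}\tag{6.2}$$
This passes to the limit, since $t'_e$ is atomless and so $\{D+\tau=0\}$ is null. On this event $X'$ therefore has every almost sure property of $X$. By (6.1), $\tau>0$ has positive conditional probability given $X$.

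**Step 2: half-infinite detours have infinite cost.** Put $\eta_i=\lim_{k\to\infty}c(\{i\},[k,\infty))$. By stationarity, $\inf_{i\le0}\eta_i=\inf_{i>0}\eta_i$ almost surely. A change with $\tau>0$ raises the first infimum by $\tau$ and leaves the second unchanged. The equality must also hold for $X'$, so all $\eta_i$ are infinite. In the same way, $\lim_{i\to-\infty}c((-\infty,i],\{k\})=\infty$ for all $k$.

This has two consequences. First, splitting both half-lines at $\pm R$ and letting $R\to\infty$ gives
$$D=\min(D_0,\xi),\qquad\text{where }D_0=\inf_{i\le0<k}c(i,k)\text{ is a function of }Y.\tag{6.3}$$

Second, say that a finite-volume configuration has a *$(K,R,R')$-escape* if some path from the root to $x$ avoids $\gamma[R,R']$ and has time at most $T(\gamma_0,x)+K$. Such a path contains a detour from some $i<R$ to some $k>R'$. Comparing times shows that $i\ge-K$ and that the detour costs at most $K$. So for fixed $K,R\ge1$,
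$$\lim_{R'\to\infty}\limsup_j\mathbb Q_j\big(\text{there is a }(K,R,R')\text{-escape}\big)=0.\tag{6.4}$$

**Step 3: lack of memory.** Let $\kappa_Y$ be the conditional law of $\xi$ given $Y$. The points $Y$ and $Y'$ differ in one weight, so $\kappa_{Y'}=\kappa_Y$ by Lemma 2.2.

Condition (6.2) on $(Y,Y')$ with $\tau>0$, and use (6.3). We find that $\kappa_Y$ translated by $\tau$ equals $\kappa_Y$ conditioned on $\{\xi>\tau\}$. Thus
$$\kappa_Y(\xi>\tau+r)=\kappa_Y(\xi>\tau)\,\kappa_Y(\xi>r)\qquad(r\ge0).$$
So either $\kappa_Y=\delta_\infty$, or $\kappa_Y$ has an exponentially decaying tail.

**Step 4: the second case is impossible.** Otherwise $\mathcal A=\{Y:\int e^{\alpha\xi}d\kappa_Y\le2\}$ has positive measure for some $\alpha>0$.

Resample all edges of the cube $B=B_k$ around the root. Let $\gamma_{-i}$ and $\gamma_l$ be the first and last vertices of $\gamma$ in $B$. Define the gain
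$$H_k=t(\gamma[-i,l])-T'_B(\gamma_{-i},\gamma_l)\le Ck.$$
By Lemma 6.1 and (6.1), $\mathbb E'e^{\alpha H_k}$ grows exponentially in $k$, almost surely. By Fatou's lemma, we reach a contradiction once we prove
$$\mathbb Q\big[1_{\mathcal A}\,e^{\alpha H_k};\,H_k>0\big]\le|B|\;\mathbb Q\big[1_{\mathcal A}\,e^{\alpha\xi}\big]\le Ck^d.\tag{6.5}$$

Fix $k$ and work in finite volume on $\{H_k>0\}$. The passage time has dropped by at least $H_k$. So in the new environment, every path from the source to $x$ that avoids $B$ is slower than the new geodesic $\tilde\gamma$ by at least $H_k$. In particular $\tilde\gamma$ visits $B$.

Let $\tilde X$ be the new configuration, rooted at the first such visit. For each fixed old root, the resampled environment has the original law. Each new root arises from at most $|B|$ old roots. So the law of $\tilde X$ is at most $|B|\,\mathbb Q_j$.

Take a joint subsequential limit of $X$, the new weights, $\tilde X$, and the displacement between the two roots. On the open set $\{H_k>0\}$, the law of $\tilde X$ is at most $|B|\,\mathbb Q$. By Lemma 2.2, (6.5) now follows from the two facts below. Choose $R=R(k)$ so that both geodesics are outside $B$ at all indices of modulus at least $R$.

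*(i) $Y$ and $\tilde Y$ are asymptotic.* Join the old root inside $B$ to the last vertex of $\tilde\gamma$ in $B$, and continue along $\tilde\gamma$. In the old environment this path is optimal up to a constant $K(k)$. By (6.4), it meets $\gamma[R,R']$, except on a set whose measure tends to zero as $R'\to\infty$. After the meeting point both geodesics avoid $B$, so they coincide by uniqueness. In the limit they therefore eventually coincide, and the environments differ on finitely many edges.

*(ii) $\tilde\xi\ge H_k$.* Let $R'\ge R$. A detour of $\tilde\gamma$ from below $-R'$ to above $R'$ with cost less than $H_k$ must visit $B$. Joining the new root to it inside $B$ gives a $(K(k),R,R')$-escape for $\tilde X$. By (6.4) and the bound on the law of $\tilde X$, the measure of this event tends to zero as $R'\to\infty$.

This proves that $\xi=\infty$ almost surely.

**Step 5: $|U|=\infty$.** Now $D=D_0$ is a function of $Y$. Suppose $\{U\in\mathbb R\}$ has positive measure, and restrict to it. By (6.2) and Lemma 2.2, the conditional law of $U$ given $Y$ is invariant under translation by some $\tau>0$. This is impossible. $\square$

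A path from the source to $x$ that is within $K$ of optimal and avoids a stretch of $\gamma$ contains a detour over that stretch of cost at most $K$. So $\xi=\infty$ and stationarity give, for fixed $K$ and $R$,
$$\lim_{R'\to\infty}\limsup_j\mathbb Q_j\big(\text{a path within }K\text{ of optimal avoids }\gamma[R,R']\text{ or avoids }\gamma[-R',-R]\big)=0.\tag{6.6}$$

## 7. Differentiability of the limit shape

Shears were used to prove differentiability in continuum models in [BD]. Here we shear the lattice along hyperplanes, and use (6.6) to show that each shear acts locally.

Suppose $g$ has two subgradients at a nonzero point. The face of the unit ball of $g$ on which both equal $1$ contains an extreme point, and both are subgradients there. So it suffices to prove differentiability at each $\hat x$ with $|\hat x|=1$ for which $\hat x/g(\hat x)$ is extreme. By symmetry we may assume $\hat x_1>0$.

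Let $y\in\{\pm e_2,\dots,\pm e_d\}$, and let $\partial_y$ denote the one-sided directional derivative.

**Lemma 7.1.** If $n=|x_j|\to\infty$ and $x_j/n\to\hat x$, then
$$\partial_yg(\hat x)\le\liminf_j\big[\mathbb ET(0,x_j+y)-\mathbb ET(0,x_j)\big].$$

**Proof of Theorem 5.** Apply the lemma to $(x_j,y)$ and to $(x_j+y,-y)$. Adding gives $\partial_yg(\hat x)+\partial_{-y}g(\hat x)\le0$. So all subgradients at $\hat x$ agree on $e_2,\dots,e_d$. They also agree on $\hat x$, so they are equal. A differentiable convex function is $C^1$. $\square$

*Proof of Lemma 7.1.* Write $x=x_j$, and let $x_1$ be its first coordinate.

**Step 1: crossings.** Every local limit satisfies $\mathbb Q[v]=\hat x$ and $\mathbb Q[s]=g(\hat x)$. By (6.1),
$$g(\hat x)\le\mathbb Q[g(v)]\le\mathbb Q[s]=g(\hat x).$$
So $\hat x/g(\hat x)$ is an average of the points $v/g(v)$. By extremality, $v$ is a positive multiple of $\hat x$. Hence $v_1\ge\hat x_1/b$ almost surely.

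For $0\le h<x_1$, let $N_h\ge1$ be the number of times $\gamma$ crosses the plane $\Pi_h=\{z_1=h+\frac12\}$. Call $h$ *$R$-simple* if all these crossings lie among $R$ consecutive steps. We claim that
$$\lim_{R\to\infty}\limsup_j\ n^{-1}\mathbb E\sum_hN_h1\{h\text{ is not }R\text{-simple}\}=0.\tag{7.1}$$

Call an index $l$ slow if $(\gamma_{l+k}-\gamma_l)_1<k\hat x_1/2b$. For large $j$, the expected number of slow indices is at most $\varepsilon_kn$, where $\varepsilon_k\to0$ as $k\to\infty$. If $h$ is not $R$-simple, the stretch between its first and last crossings has more than $R$ steps and advances by only $1$ in direction $e_1$. For $R\gg k$, a fixed positive fraction of its indices must be slow. By the covering lemma for intervals, the union of all such stretches has expected length at most $C\varepsilon_kn$. Each step crosses at most one plane, so (7.1) follows.

**Step 2: one shear.** Let $t^h$ be obtained by translating by $y$ the weights of all edges contained in $\{z_1>h\}$. It has the same law as $t$. Let $T^h$ be its passage time, $\gamma^h$ its geodesic from $0$ to $x+y$, and $N_h'$ the number of times $\gamma^h$ crosses $\Pi_h$. Put
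$$\Delta_h=T^h(0,x+y)-T(0,x).$$
Then $\mathbb E\Delta_h=\mathbb ET(0,x+y)-\mathbb ET(0,x)$ for every $h$.

A path can be carried from either environment to the other by adding one edge at each crossing. Hence $-bN'_h\le\Delta_h\le bN_h$. Since $\gamma^h$ has the law of the geodesic to $x+y$, (7.1) also holds for the $\gamma^h$.

Root $\gamma$ at its first crossing of $\Pi_h$. Distinct levels have distinct roots. For $R<R_1<R'$, call $h$ *good* if:

* $h$ is $R$-simple for both $\gamma$ and $\gamma^h$;
* every $\gamma_i$ with $R_1\le|i|\le R'$ is at distance more than $R+1$ from $\Pi_h$;
* every path from $0$ to $x$ within $2bR$ of optimal meets both $\gamma[-R',-R_1]$ and $\gamma[R_1,R']$.

Fix $\varepsilon>0$. Choose $R$ by (7.1), then $R_1$ using $v_1>0$, then $R'$ by (6.6). This makes the expected fraction of bad levels as small as we like. By (7.1), the crossing numbers at a uniformly chosen level are uniformly integrable. So we can arrange that for large $j$,
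$$\mathbb E\sum_{h\text{ bad}}b\,(N_h+N_h')\le\varepsilon n.\tag{7.2}$$

Let $h$ be good. Carrying $\gamma^h$ back to $t$ gives a path within $2bR$ of optimal. It therefore visits some $\gamma_i$ with $-R'\le i\le-R_1$ and some $\gamma_k$ with $R_1\le k\le R'$. These points are more than $R+1$ from $\Pi_h$, on opposite sides. So $\gamma^h$ visits $\gamma_i$ before its first crossing, and $\gamma_k+y$ after its last. Consequently
$$T^h(0,x+y)\ge T(0,\gamma_i)+T^h(\gamma_i,\gamma_k+y)+T(\gamma_k,x),$$
that is,
$$T^h(\gamma_i,\gamma_k+y)-T(\gamma_i,\gamma_k)\le\Delta_h.\tag{7.3}$$
Both geodesics on the left of (7.3) stay within $5bR'$ of $\Pi_h$.

**Step 3: many shears.** Fix an integer $M>20bR'$. Perform the shears at all levels $0\le h<x_1$ in one residue class mod $M$. Their number is $L=x_1/M+O(1)$. The resulting environment is i.i.d., and near each chosen plane it is a translate of $t^h$.

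Carry $\gamma$ to this environment. At good levels, replace $\gamma[i,k]$ by the path in (7.3). These replacements are disjoint and meet no other chosen plane. At bad levels, add one edge per crossing. This gives
$$\mathbb ET(0,x+Ly)\le\mathbb ET(0,x)+\sum_{h\text{ chosen}}\mathbb E\big[\Delta_h+b(N_h+N'_h)1_{h\text{ bad}}\big].$$
Average over the residue class, use (7.2), divide by $n$, and let $j\to\infty$:
$$g\Big(\hat x+\frac{\hat x_1}My\Big)-g(\hat x)\le\frac{\hat x_1}M\liminf_j\big[\mathbb ET(0,x_j+y)-\mathbb ET(0,x_j)\big]+\frac\varepsilon M .$$
By convexity the left side is at least $\frac{\hat x_1}{M}\partial_yg(\hat x)$. Multiply by $M/\hat x_1$ and let $\varepsilon\to0$. $\square$
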